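\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Nonlocal minimal spheres]{Embedded nonlocal minimal spheres in the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study surfaces with vanishing fractional mean curvature of order $s$ in the round three-sphere. By a theorem of Almgren, the only classical minimal spheres there are the equators. We prove that the nonlocal analogue of this theorem is false for every $s$ close to $1$, and that the number of non-congruent embedded nonlocal minimal spheres tends to infinity as $s\to1$. The examples are two copies of an equator joined by a single neck.
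\end{abstract}

\maketitle

\section{Introduction and main result}

Let $s\in(0,1)$ and let $E$ be an open subset of the unit sphere $S^3\subset\R^4$ with $C^2$ boundary. Its nonlocal mean curvature (NMC) at $x\in\partial E$ is
\begin{equation}\label{eq:NMC}
H_E(x):=\mathrm{PV}\int_{S^3}\big(1_{S^3\setminus E}(y)-1_E(y)\big)K_s(|x-y|)\,dy .
\end{equation}
There are three natural choices for $K_s(|x-y|)$, namely
\begin{equation}\label{eq:kernels}
|x-y|^{-3-s},\qquad \int_0^\infty\frac{\varrho^3\,d\varrho}{|x-\varrho y|^{4+s}},\qquad \int_0^\infty \mathsf p_u(x,y)\frac{du}{u^{1+s/2}},
\end{equation}
where $\mathsf p_u$ is the heat kernel of $S^3$. The second gives the Euclidean NMC of the cone over $E$. The third is the intrinsic kernel of \cite{CFS}. We treat them together by assuming only that, for $s\in[3/4,1)$,
\begin{equation}\label{eq:K}
K_s(d)=c_s\,d^{-3-s}k_s(d),\qquad c_s>0,\quad k_s(0)=1,\quad \sup_s\operatorname{Lip}_{[0,2]}k_s<\infty .
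\end{equation}
As in Euclidean space, the NMC can be written as an integral over the boundary:
\begin{equation}\label{eq:geom}
H_E(x)=\frac{2c_s}{s}\int_{\partial E}\frac{(y-x)\cdot\nu(y)}{|x-y|^{3+s}}\,\psi(|x-y|)\,dy .
\end{equation}
Here $\nu$ is the outer unit normal of $E$ in $S^3$, and $\psi$ is an explicit function with $\psi(0)=1$; see Lemma \ref{lem:geom}.

\medskip
\emph{A closed embedded $C^2$ surface $\Sigma=\partial E$ is called $s$-minimal if $H_E=0$ on $\Sigma$. It is an $s$-minimal sphere if it is also diffeomorphic to $S^2$.}
\medskip

Every equator is an $s$-minimal sphere, by symmetry. In the classical theory there are no others: Almgren \cite{Alm} and Calabi \cite{Cal} proved that a minimal two-sphere in $S^3$ is an equator. Equivalently, a minimal cone in $\R^4$ over a two-sphere is flat. The corresponding question in higher dimensions is Chern's spherical Bernstein problem. It has a negative answer in every $S^n$ with $n\ge4$, by work of Hsiang \cite{Hsi}, Tomter \cite{Tom}, and Qin, Wang and Zhou \cite{QWZ}. Thus $S^3$ is the only sphere of dimension at least three in which this rigidity holds.

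Nonlocal minimal surfaces were introduced by Caffarelli, Roquejoffre and Savin \cite{CRS}. After normalization, the NMC tends to the mean curvature as $s\to1$, and several classical rigidity theorems are known to persist for $s$ close to $1$. In the dimension considered here, Chan, Dipierro, Serra and Valdinoci \cite{CDSV} proved this for the flatness of stable cones in $\R^4$ that are smooth outside the origin. Concerning existence, Caselli, Florit-Simon and Serra \cite{CFS} found infinitely many nonlocal minimal hypersurfaces in every closed manifold, by a min-max method which does not prescribe their topology. To our knowledge, it has not been decided for any $s$ whether Almgren's theorem holds for $s$-minimal surfaces.

We show that it fails for all $s$ close to $1$. Our spheres bound a thin slab around the equator $S^2=\{x_4=0\}$, with one small hole at $e_3=(0,0,1,0)$. Put
\[
\e:=1-s,\qquad \mu:=\sqrt{\e/2}.
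\]
Away from the hole the slab is close to $\{|x_4|<\mu Z\}$, where $Z$ is a positive solution of
\begin{equation}\label{eq:limit}
\Delta_{S^2}Z+2Z=\frac2Z .
\end{equation}
A function on $S^2$ is called \emph{zonal} if it depends only on $x_3$.

\begin{theorem}\label{th:main}
Assume \eqref{eq:K}. There are positive zonal solutions $Z_1\equiv1,Z_2,Z_3,\dots$ of \eqref{eq:limit} for which the following holds. For every $n\ge1$ there is $s_n<1$ such that, for all $s\in(s_n,1)$, the sphere $S^3$ contains pairwise non-congruent embedded $s$-minimal spheres $\Sigma^1_s,\dots,\Sigma^n_s$, none of which is an equator. They have the following properties.
\begin{itemize}
\item[(i)] $\Sigma^j_s$ is invariant under the rotations of the $(x_1,x_2)$-plane and under $x_4\mapsto-x_4$.
\item[(ii)] As $s\to1$, $\Sigma^j_s$ converges to $S^2$ in the Hausdorff distance, and its area tends to $8\pi$.
\item[(iii)] Outside any fixed neighborhood of $e_3$ we have $|x_4|=(Z_j(x_3)+o(1))\mu$ on $\Sigma_s^j$. The set $\Sigma^j_s\cap S^2$ is a circle of radius $(Z_j(1)+o(1))\,\mu/\log(1/\mu)$.
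\end{itemize}
\end{theorem}

The two sides of the slab attract each other, and this produces the right-hand side of \eqref{eq:limit}. At $Z\equiv1$ the linearization of \eqref{eq:limit} is $\Delta_{S^2}+4$. Unlike the Jacobi operator $\Delta_{S^2}+2$ of the equator, this operator is invertible, so the sheets can absorb the force exerted by a single catenoidal neck.

In the proof we take the classical mean curvature as the unknown and recover the surface from it by shooting from the neck. The surface then comes with an exactly conformal parametrization. In it, the NMC is a multiple of $(1-\Delta)^{-\e/2}$ applied to the rescaled mean curvature, plus the attraction of the opposite sheet, plus a smoother remainder. This allows us to conclude with Schauder's fixed point theorem.

Taking the second kernel in \eqref{eq:kernels}, we obtain a Euclidean statement.

\begin{corollary}\label{cor:cones}
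For every $n\geq 1$ and all $s$ sufficiently close to $1$, there are $n$ pairwise non-congruent open cones $C\subset\R^4$, none of them a half-space, such that $\partial C\cap S^3$ is an embedded $C^2$ two-sphere and
\[
\mathrm{PV}\int_{\R^4}\frac{1_{\R^4\setminus C}(y)-1_C(y)}{|x-y|^{4+s}}\,dy=0\qquad\text{for all }x\in\partial C\setminus\{0\}.
\]
\end{corollary}

Our method requires $s$ to be close to $1$. We do not decide whether such spheres exist for every $s\in(0,1)$, or whether there are infinitely many for a fixed $s$.

The interaction of sheets at distance of order $\sqrt{1-s}$ was discovered by D\'avila, del Pino and Wei \cite{DPW}, who used it to construct a fractional catenoid and a two-sheeted $s$-minimal surface in $\R^3$. Theirs is the closest earlier work, and \eqref{eq:limit} is the spherical form of their interaction equation; see also \cite{CDSV}. Classical minimal doublings of the equator were constructed by Kapouleas \cite{Kap}, and they have many necks. The solutions $Z_j$, $j\ge2$, come from oscillation around a singular solution, the mechanism used by Hsiang \cite{Hsi}. In Euclidean space, the boundary formula for the NMC of a symmetric slab, split into the contributions of a sheet and of its mirror image, appears in \cite{CFSW} and \cite[Lemma 2.1]{MNT}. We use the same splitting on $S^3$.

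Section \ref{s:op} contains \eqref{eq:geom} and the equations for surfaces of revolution. In Section \ref{s:model} we find nondegenerate solutions of \eqref{eq:limit}, build a family of embedded spheres from each of them, and state the expansion of their NMC. Theorem \ref{th:main} and Corollary \ref{cor:cones} are proved in Section \ref{s:proof}. The proof of the expansion is postponed to Section \ref{s:exp}.

\section{The NMC operator and surfaces of revolution}\label{s:op}

\subsection{The NMC operator}

\begin{lemma}\label{lem:kernels}
The three kernels in \eqref{eq:kernels} satisfy \eqref{eq:K}.
\end{lemma}

\begin{proof}
For the first one, $k_s\equiv1$. In the second we have $|x-\varrho y|^2=(1-\varrho)^2+\varrho d^2$, where $d=|x-y|$. Substituting $\varrho=e^u$ and $2\sinh(u/2)=vd$, we get
\[
d^{3+s}K_s(d)=\int_\R\frac{g(vd)\,dv}{(1+v^2)^{(4+s)/2}},\qquad g\big(2\sinh\tfrac u2\big):=\frac{\cosh((2-s/2)u)}{\cosh(u/2)} .
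\]
Since $|g'(v)|\le C(1+|v|)^{2-s}$, this is uniformly Lipschitz in $d$.

The third kernel is smooth off the diagonal, uniformly in $s$. Let $\theta$ be the geodesic distance. By the explicit formula for the heat kernel of $S^3$, near the diagonal $K_s$ is a uniformly smooth function plus
\[
\frac{\theta}{\sin\theta}\int_0^1\frac{e^{u-\theta^2/4u}}{(4\pi u)^{3/2}}\frac{du}{u^{1+s/2}}
=\frac{\theta^{-3-s}}{(4\pi)^{3/2}}\,\frac{\theta}{\sin\theta}\int_0^{\theta^{-2}}e^{\theta^2v-1/4v}\,v^{-(5+s)/2}\,dv .
\]
The last integral is uniformly Lipschitz in $\theta$. For both kernels the value of $d^{3+s}K_s(d)$ at $d=0$ is bounded away from zero.
\end{proof}

\begin{lemma}\label{lem:geom}
Formula \eqref{eq:geom} holds with
\[
\psi(d):=\frac{s\,d^s}{(1-d^2/4)^{3/2}}\int_d^2\varrho^{-1-s}k_s(\varrho)(1-\varrho^2/4)^{1/2}\,d\varrho .
\]
Moreover, uniformly for $s\in[3/4,1)$ and $d\in(0,2)$,
\begin{equation}\label{eq:psi}
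|\psi(d)-1|\le Cd^{1/2},\qquad |d\,\psi'(d)|\le C .
\end{equation}
\end{lemma}

\begin{proof}
For $d\le1$ the integral equals $d^{-s}/s+O(\log(2/d))$, which gives \eqref{eq:psi} in this range. The substitution $\varrho=2-(2-d)v$ shows that $\psi$ is uniformly Lipschitz on $[1,2]$.

Let $\theta(y)$ be the geodesic distance from $x$, and consider on $S^3\setminus\{x\}$ the vector field
\[
-\frac{\nabla\theta}{\sin^2\theta}\int_\theta^\pi K_s\big(2\sin\tfrac v2\big)\sin^2v\,dv=\frac{c_s}{s}\,\frac{\psi(|x-y|)}{|x-y|^{3+s}}\,\big(x-(x\cdot y)y\big).
\]
Its divergence is $K_s(|x-y|)$. Apply the divergence theorem in $E$ and in its complement, after removing the ball of radius $\varrho$ about $x$. The two parts of the boundary of this ball differ in area by $O(\varrho^3)$, so together they contribute $O(\varrho^{1-s})$. Letting $\varrho\to0$ and using $y\cdot\nu(y)=0$, we obtain \eqref{eq:geom}.
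\end{proof}

\subsection{Profile curves}
We denote the components of a vector of $\R^3$ by the subscripts $r,t,z$. Let $\gamma=(r,t,z)$ and $T$ be orthonormal vectors depending on $\tau$, with $r>0$, and let $\nu=T\times\gamma$. For a function $h$, consider the system
\begin{equation}\label{eq:ode}
\gamma'=rT,\qquad T'=-r\gamma+(\nu_r+rh)\nu .
\end{equation}
It preserves orthonormality and the sign of $r$. The map
\[
X(\tau,\varphi):=(r\cos\varphi,\,r\sin\varphi,\,t,\,z)\in S^3
\]
induces the metric $r^2(d\tau^2+d\varphi^2)$. Its unit normal is obtained by rotating $\nu$ and is again denoted by $\nu$. Since $(1,0,0)=r\gamma+T_rT+\nu_r\nu$, the system \eqref{eq:ode} gives
\begin{equation}\label{eq:lap}
X_{\tau\tau}+X_{\varphi\varphi}=r^2(h\nu-2X),\qquad\text{in particular}\quad z''=r^2(h\nu_z-2z).
\end{equation}
Put $y:=-\nu_r$, $J:=ry=tz'-zt'$ and $\kappa:=y/r$. The principal curvatures of $X$ are $\kappa$ and $h-\kappa$. We have $r^2+T_r^2+y^2=1$ and
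\begin{gather}
(\log r)'=T_r,\qquad y'=(rh-y)T_r,\qquad T_r'=y(y-rh)-r^2,\label{eq:yT}\\
J'=r^2hT_r,\qquad \kappa'=(h-2\kappa)T_r.\label{eq:J}
\end{gather}
Where $r<1$, the angle $\vartheta=\arg(t+iz)$ satisfies
\begin{equation}\label{eq:angle}
\vartheta'=\frac{J}{1-r^2},\qquad z=\sqrt{1-r^2}\,\sin\vartheta,\qquad z'=\frac{tJ-zrr'}{1-r^2}.
\end{equation}
Finally,
\begin{equation}\label{eq:nuz}
\nu_z^2=1-z^2-(z'/r)^2,\qquad \big(\arg(t+ir)\big)'=\frac{r\nu_z}{1-z^2}.
\end{equation}

\section{Properties of the limit equation and of the model surfaces}\label{s:model}

\subsection{Nondegenerate solutions of the limit equation}
We call a positive zonal solution $Z$ of \eqref{eq:limit} \emph{nondegenerate} if the kernel of $\Delta_{S^2}+2+2Z^{-2}$ contains no nonzero zonal function. We use the coordinate $\sigma\in\R$ given by $x_3=-\tanh\sigma$, in which \eqref{eq:limit} reads
\begin{equation}\label{eq:limitode}
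Z_{\sigma\sigma}=\sech^2\sigma\,\Big(\frac2Z-2Z\Big).
\end{equation}
The notation $Z(1)$ always refers to the value at $x_3=1$, that is, at $\sigma=-\infty$.

\begin{proposition}\label{prop:Z}
Equation \eqref{eq:limit} has nondegenerate positive zonal solutions $Z_1\equiv1,Z_2,\dots$ such that the values $Z_j(1)$ are pairwise distinct.
\end{proposition}

\begin{proof}
The constant solution is nondegenerate because $4$ is not of the form $j(j+1)$.

For small $A>0$, let $Z_A$ solve \eqref{eq:limitode} with $Z_A\to A$ and $Z_A'\to0$ as $\sigma\to-\infty$. Then $v=Z_A\cosh\sigma$ solves
\begin{equation}\label{eq:v}
v''-2\tanh\sigma\,v'+v=\frac2v .
\end{equation}
The energy $\frac12v'^2+\frac12v^2-2\log v$ is nonincreasing for $\sigma\le0$, so $v$ is defined and positive up to $\sigma=0$. Put $\alpha=\log(A/2)$. The function $u(\xi)=Z_A(\xi+\alpha)/A$ solves
\[
u''=\frac{e^{2\xi}}{(1+A^2e^{2\xi}/4)^2}\Big(\frac2u-2A^2u\Big),\qquad u(-\infty)=1,\quad u'(-\infty)=0 .
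\]
The associated Volterra equation depends smoothly on $A^2$, down to $A=0$. Also $v(\xi+\alpha)=u(\xi)(e^{-\xi}+A^2e^\xi/4)$. Hence, as $\alpha\to-\infty$, the function $v(\cdot+\alpha)$ converges in $C^2_{\rm loc}$ to a nonconstant solution $V$ of $V''+2V'+V=2/V$, and its derivative with respect to $\alpha$ converges to $0$. By energy dissipation, $(V,V')\to(\sqrt2,0)$ as $\xi\to\infty$. The convergence is exponential, since this equilibrium has eigenvalues $-1\pm i$.

Equation \eqref{eq:v} can be written as
\[
v''-2\tanh\sigma\,v'+2(v-\sqrt2)=(v-\sqrt2)^2/v .
\]
The associated homogeneous equation has the explicit solution
\[
\phi(\sigma)=e^{i\sigma}(i\cosh\sigma-\sinh\sigma),\qquad \phi'(\sigma)=-2e^{i\sigma}\cosh\sigma .
\]
Define $c(\sigma)\in\mathbb C$ by $(v-\sqrt2,v')=\re\big(c\,(\phi,\phi')\big)$. Since $\im(\bar\phi\phi')=2\cosh^2\sigma$, the quantity $e^{-\sigma}|c|$ is comparable to $|v-\sqrt2|+|v'|$ for $\sigma\le0$. As long as it is small, variation of constants gives
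\begin{equation}\label{eq:amp}
|c'|\le Ce^{-\sigma}|c|^2,\qquad |(\partial_\alpha c)'|\le Ce^{-\sigma}|c|\,|\partial_\alpha c| .
\end{equation}
Define the amplitude $c_V(\xi)$ of $V$ in the same way, with $\phi$ replaced by its leading part $\frac{1+i}2e^{(i-1)\xi}$ at $-\infty$. The first estimate in \eqref{eq:amp} holds for $c_V$, so $c_V'/c_V$ decays exponentially. Thus $c_V\to c_\infty\ne0$ and $c_V'\to0$ as $\xi\to\infty$.

Fix a large $R$. At $\sigma=\alpha+R$ we have, as $\alpha\to-\infty$,
\[
c=e^{(1-i)\alpha}\big(c_V(R)+o(1)\big),\qquad \partial_\alpha c=e^{(1-i)\alpha}\big((1-i)c_V(R)-c_V'(R)+o(1)\big).
\]
By \eqref{eq:amp} and a continuity argument, both quantities change by a factor $1+O(e^{-R})$ on $[\alpha+R,0]$. Since $R$ is arbitrary,
\[
c(0)=e^{(1-i)\alpha}(c_\infty+o(1)),\qquad \partial_\alpha c(0)=(1-i+o(1))\,c(0).
\]
At $\sigma=0$ we have $Z_A-\sqrt2=-\im c$ and $Z_A'=-2\re c$. So $Z_A'$ vanishes at $\sigma=0$ for a sequence of values $A\to0$. For these $A$, even reflection gives a positive solution of \eqref{eq:limit} on $S^2$, the singularities at the poles being removable.

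For these $A$ the number $c(0)$ is purely imaginary and nonzero. Hence both $\partial_AZ_A$ and $\partial_AZ_A'$ are nonzero at $\sigma=0$ when $A$ is small. A zonal element of the kernel is bounded at $-\infty$, so it is a multiple of $\partial_AZ_A$ on $\sigma\le0$. The zonal kernel is therefore at most one-dimensional, and by symmetry its elements are even or odd in $\sigma$. It follows that this kernel is trivial.
\end{proof}

\subsection{The model surfaces}
Fix a nondegenerate solution $Z$, regarded as a smooth function of $t\in[-1,1]$, and put
\[
Z_*:=Z(1),\qquad a_0:=\frac{\mu Z_*}{\log(1/\mu)},\qquad L:=\log\frac1{a_0},\qquad I:=[a_0/2,\,2a_0].
\]
Note that $a_0L=(Z_*+o(1))\mu$ as $s\to1$. Choose a smooth nonincreasing function $m_0$ with $m_0(\sigma)=1$ for $\sigma\le0$ and $m_0(\sigma)=e^{-\sigma}$ for $\sigma\ge1$. Set
\[
m(\tau):=m_0(|\tau|-L),\qquad \ell(\tau):=\min\{1,e^{|\tau|-L}\}.
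\]
Let $M$ be the completion of $\R\times S^1$ in the metric $m^2(d\tau^2+d\varphi^2)$. It is a smooth two-sphere, made of a long cylinder and two caps. Its curvature, the derivatives of its curvature and its injectivity radius are controlled independently of $L$.

We write $d(p,q)$, $dq$, $\nabla$ and $\Delta$ for the distance, area element, gradient and Laplacian of $M$, and $p\mapsto p^*$ for the reflection $\tau\mapsto-\tau$. For $\beta\in(0,1]$ let
\[
\|f\|_\beta:=\|f\|_\infty+\sup_{0<d(p,q)\le1}\frac{|f(p)-f(q)|}{d(p,q)^\beta},
\]
so that $\|f\|_\beta\le C\|f\|_\infty^{1-\beta/\beta'}\|f\|_{\beta'}^{\beta/\beta'}$ for $\beta<\beta'$. For $\delta\in(0,1)$ put
\[
B_\delta:=\big\{F\in C^{1/4}(M):\ F\text{ depends only on }|\tau|,\ \|F\|_{1/4}\le\delta\big\}.
\]
From now on, the constants $C$ and $c$, and those implicit in $O(\cdot)$ and $\asymp$, do not depend on $s$, on $\delta$, or on $(F,a)\in B_\delta\times I$. The symbol $o(1)$ refers to $s\to1$ and is uniform in $(F,a)$.

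Given $(F,a)\in B_\delta\times I$, we solve \eqref{eq:ode} for $\tau\ge0$ with
\begin{equation}\label{eq:shoot}
rh=r\Big(\frac{4\mu}{Z(t)}-\frac{2z}{Z(t)^2}\Big)+\mu mF,\qquad \gamma(0)=(a,\sqrt{1-a^2},0),\qquad T(0)=(0,0,1).
\end{equation}
The bracket is the linearization of $2\mu^2/z$ at $z=\mu Z$. The solution is global and depends continuously on $(F,a)$. We write $\lambda:=r/m$. The next result selects the parameters for which the curve closes up at the axis.

\begin{proposition}\label{prop:shoot}
For $\delta$ small and $s$ close to $1$, the set $B_\delta\times I$ is the disjoint union of a closed set $\cS$ and two relatively open sets $\cU_-\supset B_\delta\times\{a_0/2\}$ and $\cU_+\supset B_\delta\times\{2a_0\}$. For $(F,a)\in\cS$ the following hold.
\begin{itemize}
\item[(i)] $\lambda\asymp\ell$ for $\tau\ge0$.
\item[(ii)] $z>0$ for $\tau>0$. For $\tau\ge1/2$ we have $z\asymp a\min\{\tau,L\}$, $|z'|\le Cmz$ and $\nu_z>0$.
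\item[(iii)] $|a/a_0-1|\le C\delta+o(1)$. For each fixed $R$, we have $|z/\mu-Z(t)|\le C\delta+o(1)$ on $\{\tau\ge L-R\}$, with $C$ independent of $R$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the neck.} Let $r_1\in(0,1/3)$ be a small constant, to be fixed below. Consider the maximal interval $[0,\tau_1]$ on which $r\le r_1$ and $|z|\le(3Z_*+1)\mu$. On it $|rh|\le C\mu$. By \eqref{eq:yT} and \eqref{eq:angle}, on bounded intervals
\begin{equation}\label{eq:cat}
y\to\sech\tau,\qquad T_r\to\tanh\tau,\qquad (r/a,\,z/a)\to(\cosh\tau,\,\tau)\ \text{ in }C^1 .
\end{equation}
In particular $|y(2)|<1/3$ and $T_r(2)>0$. While $|y|\le1/3$ we have $T_r=\sqrt{1-r^2-y^2}>1/2$. The equation $y'=(O(\mu)-y)T_r$ then shows that, on $[2,\tau_1]$,
\[
|y|\le1/3,\qquad |y|\le Ce^{-\tau/2}+C\mu .
\]
Thus $r$ grows exponentially and $\tau_1=O(L)$. Since $0\le1-T_r\le r^2+y^2$ there and $\mu^2L\to0$, we get $r\asymp ae^\tau$ on $[0,\tau_1]$. Integrating \eqref{eq:J} and \eqref{eq:angle}, and using $\mu^2\le a\le\mu$, we find $J=a+O(\mu r)$ and
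\begin{equation}\label{eq:neck}
z=a\tau+O(\mu r),\qquad z'=a+O(\mu r)\qquad\text{on }[0,\tau_1].
\end{equation}
The constants here do not depend on $r_1$. Moreover $a\tau_1\le(2Z_*+o(1))\mu$. So if $r_1$ is small, the bound on $|z|$ is never attained. Hence $r(\tau_1)=r_1$ and $\tau_1=L+O(1)$.

On $[1/2,\tau_1]$ we have $\mu r/(a\tau)\le Cr_1e^{\tau-\tau_1}L/\tau\le Cr_1+o(1)$. We fix $r_1$ so small that \eqref{eq:neck} gives $z\asymp a\tau$ and $|z'|\le Cz$ on this interval. Also $z>0$ on $(0,2]$ and $\nu_z>0$ on $[1/2,2]$, by \eqref{eq:cat}. On $[2,\tau_1]$ we have $|z'/r|\le1/2$ by \eqref{eq:angle}, so $\nu_z$ stays positive by \eqref{eq:nuz}. This proves (i) and (ii) on $[0,\tau_1]$, for all $(F,a)$.

\emph{Step 2: the sheet.} Let $\sigma:=\tau-\tau_1+\sigma_1$, where $\sigma_1<0$ and $\sech\sigma_1=r_1$. Then $\sigma=\tau-L+O(1)$. At $\tau_1$ both $z$ and $T_z$ are $O(\mu)$. By Gronwall's inequality, on bounded $\sigma$-intervals
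\begin{equation}\label{eq:sheet}
\gamma=(\sech\sigma,\,-\tanh\sigma,\,0)+O(\mu)\ \text{ in }C^1,\qquad \nu_z=1+O(\mu).
\end{equation}
Take any sequence of parameters with $s\to1$ and $a/a_0\to b$. By \eqref{eq:lap}, \eqref{eq:limitode} and \eqref{eq:shoot}, a subsequence of $z/\mu-Z(-\tanh\sigma)$ converges in $C^1_{\rm loc}(\R)$ to a solution of
\begin{equation}\label{eq:W}
W''+\sech^2\sigma\,(2+2Z^{-2})W=g,\qquad |g|\le\delta\sech\sigma\,\min\{1,Ce^{-\sigma}\}.
\end{equation}
By \eqref{eq:neck}, $W(-\infty)=(b-1)Z_*$ and $W'(-\infty)=0$.

Let $W_0$ solve the homogeneous equation with $W_0(-\infty)=1$ and $W_0'(-\infty)=0$, and write $\sigma_+=\max\{\sigma,0\}$. The potential decays exponentially, so Gronwall's inequality for the Volterra equation gives $|W_0|\le C(1+\sigma_+)$ and
\begin{equation}\label{eq:W1}
W=(b-1)Z_*W_0+W_1,\qquad |W_1|\le C\delta(1+\sigma_+),\qquad |W_1'|\le C\delta .
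\end{equation}
Also $W_0'=c_*+O(\sigma e^{-2\sigma})$ as $\sigma\to\infty$, for some constant $c_*$. If $c_*$ were zero, $W_0$ would be bounded and would extend to a zonal element of the kernel on $S^2$. Since $Z$ is nondegenerate, $c_*\ne0$.

\emph{Step 3: closing up.} Let $\sigma_0$ be a large constant, let $r_0=\sech\sigma_0$, and let $\tau_0$ be the time at which $\sigma=\sigma_0$. This time depends continuously on $(F,a)$. By Step 2, at $\tau_0$ we have
\begin{equation}\label{eq:flux}
|z|\le C\sigma_0\mu,\qquad J/\mu=-(a/a_0-1)Z_*c_*+O(\delta)+O(\sigma_0e^{-2\sigma_0})+o(1),
\end{equation}
with constants independent of $\sigma_0$. Define
\[
\cS:=\{(F,a):\ |\kappa|\le\mu/r_0\ \text{ for all }\tau\ge\tau_0\}.
\]
Suppose that $|\kappa|\le\mu/r_0$ on an interval $[\tau_0,\tau]$. There $r$ decreases and $-1\le T_r\le-1/2$, so $m\le Cr$. Since $J=\kappa r^2$, \eqref{eq:angle} and \eqref{eq:flux} give $|z|\le C\sigma_0\mu$. Hence, if $\sigma_0$ is large,
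\[
|h|\le C\sigma_0\mu<2\mu/r_0 .
\]
By \eqref{eq:J}, the first time $|\kappa|$ reaches $\mu/r_0$ it crosses this value transversally. We split the complement of $\cS$ according to the sign of $\kappa$ at the first time $\tau\ge\tau_0$ at which $|\kappa|\ge\mu/r_0$. By transversality both parts are open.

Fix $\sigma_0$ large, and take $\delta$ small. For $a=a_0/2$ and $a=2a_0$, \eqref{eq:flux} gives
\[
|\kappa(\tau_0)|\ge\frac{|c_*|Z_*\mu}{4r_0^2}>\frac\mu{r_0},
\]
and the signs of $\kappa(\tau_0)$ are opposite in the two cases. We label the two open sets $\cU_\pm$ accordingly.

\emph{Step 4: estimates on $\cS$.} Let $(F,a)\in\cS$. For $\tau\ge\tau_0$ we have $0\le1+T_r\le r^2+y^2\le Cr^2$. Hence $r\asymp e^{-\sigma}\asymp m$, and (i) follows. By \eqref{eq:angle},
\begin{equation}\label{eq:cap}
|z'|\le C\mu r^2\qquad\text{for }\tau\ge\tau_0 .
\end{equation}
So every limit $W$ of a sequence in $\cS$ satisfies $W'(\infty)=0$. By \eqref{eq:W1} this forces $|b-1|\le C\delta$, and then $|W|\le C\delta(1+\sigma_+)$. Integrating \eqref{eq:W} from $+\infty$ gives $|W'|\le C\delta(1+\sigma)e^{-2\sigma}$ for $\sigma\ge0$. Therefore $|W|\le C\delta$ on $\R$. By \eqref{eq:cap} and $|t'|\le r$, the convergence is uniform up to $\sigma=+\infty$. This proves (iii).

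For small $\delta$, (iii) gives $z\asymp\mu\asymp aL$ on $[\tau_1,\infty)$. The rest of (ii) follows from \eqref{eq:sheet}, \eqref{eq:cap} and \eqref{eq:nuz}.
\end{proof}

For $(F,a)\in\cS$ we extend $r$, $t$ and $h$ evenly in $\tau$, and $z$ oddly. With
\begin{equation}\label{eq:U}
h_0:=\frac{4\mu}{Z(t)}-\frac{2|z|}{Z(t)^2},\qquad U:=\lambda h=\lambda h_0+\mu F,\qquad \eta:=\frac{|z|}\lambda,
\end{equation}
Proposition \ref{prop:shoot} gives
\begin{equation}\label{eq:eta}
|U|\le C\mu\ \text{ everywhere},\qquad c\mu\le\eta\le C\ \text{ and }\ |\nabla z|\le C|z|\ \text{ on }\{|\tau|\ge1/2\}.
\end{equation}

\begin{proposition}\label{prop:surf}
Let $(F,a)\in\cS$. Then $X$ extends to a conformal embedding of $M$ in $S^3$, with conformal factor $\lambda$, and the following hold.
\begin{itemize}
\item[(i)] $\Delta X=\lambda U\nu-2\lambda^2X$. On the unit ball about any $p\in M$, the $C^{2,1/4}$ norm of $(X-X(p))/\lambda(p)$ is at most $C$. In particular $|\nabla\nu|+|\nabla\log\lambda|\le C$.
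\item[(ii)] For every $\rho>0$ there is $c_\rho>0$ such that, for $s$ close to $1$,
\[
|X(p)-X(q)|\ge c_\rho\,(\lambda(p)+\lambda(q))
\]
whenever $d(p,q)\ge\rho$ and either $d(p^*,q)\ge\rho$ or $|\tau(p)|\le2$.
\end{itemize}
\end{proposition}

\begin{proof}
The map $X$ is $C^1$ across $\tau=0$. It is Lipschitz on $M$, because $|\nabla X|=\sqrt2\,\lambda$. By \eqref{eq:lap} it solves the equation in (i) weakly, also at the two poles. On the ball of radius $3$ about $p$ we have $\lambda\asymp\lambda(p)$ and $|\Delta X|\le C\lambda(p)$. Interior estimates therefore bound $\nabla X/\lambda(p)$ in $C^{1/2}$, and with it $\lambda/\lambda(p)$ and $\nu$. Then $U$ is bounded in $C^{1/4}$ by \eqref{eq:U}, and Schauder estimates give (i).

The two halves of $X(M)$ lie on opposite sides of $\{x_4=0\}$. On $[0,2]$ the function $z$ is increasing, and on $[1,\infty)$ so is $\arg(t+ir)$, by \eqref{eq:nuz}. By \eqref{eq:cat}, the values of this angle on $[0,1]$ are smaller than its value at $2$. Thus $X$ is injective, and hence an embedding.

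Suppose that (ii) fails along a sequence with $s\to1$, so that $|X(p)-X(q)|=o(\lambda(p)+\lambda(q))$. Since $|X-e_3|\asymp\ell$, we have $\ell(p)\asymp\ell(q)$. If $\tau(p)$ stays bounded, so does $\tau(q)$. By \eqref{eq:cat}, $(X-e_3)/a$ converges to the standard parametrization of the catenoid, which is injective. So $d(p,q)\to0$, a contradiction.

We may therefore assume that $|\tau(p)|\to\infty$. Reflect $p$ and $q$, if necessary, into $\{\tau>0\}$. This does not change the first three components of $X(p)$ and $X(q)$. If $\ell(p)\to0$, then $T_r\to1$ at bounded distance from $p$, and $(X_1,X_2)/r(p)$ is asymptotic there to $e^{\tau-\tau(p)}(\cos\varphi,\sin\varphi)$. If $\ell(p)\ge c$, then $(X_1,X_2,X_3)$ converges to the parametrization of $S^2\setminus\{e_3\}$ given by \eqref{eq:sheet}, uniformly up to the pole. Both limits are injective. So $d(p,q)\to0$ or $d(p^*,q)\to0$ for the original points, again a contradiction.
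\end{proof}

\subsection{The NMC of the model surfaces}
For $(F,a)\in\cS$ and $p\in M$, put
\begin{equation}\label{eq:N}
\cN(p):=\lambda(p)^s\int_M\frac{(X(q)-X(p))\cdot\nu(q)}{|X(q)-X(p)|^{3+s}}\,\psi(|X(q)-X(p)|)\,\lambda(q)^2\,dq .
\end{equation}
By \eqref{eq:geom}, the surface $X(M)$ is $s$-minimal if and only if $\cN\equiv0$.

Let $\cB:=(1-\Delta)^{-\e/2}$ on $M$. Fix a smooth function $\omega$ of $|\tau|$, with values in $[0,1]$, which vanishes for $|\tau|\le1$ and equals $1$ for $|\tau|\ge2$. The following result is proved in Section \ref{s:exp}.

\begin{proposition}\label{prop:exp}
For $s$ close to $1$ and $f\in C^{1/2}(M)$,
\begin{equation}\label{eq:Binv}
\|\cB^{-1}f-f\|_{1/3}\le C\e\|f\|_{1/2}.
\end{equation}
Moreover, there are numbers $\Lambda_s>0$ such that, for $(F,a)\in\cS$, the function
\[
G:=\cB U+\Lambda_s^{-1}\cN
\]
satisfies
\begin{equation}\label{eq:G}
\Big\|G-\frac{2\mu^2\omega}{\eta}\Big\|_{1/2}=o(\mu).
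\end{equation}
\end{proposition}

\section{Proof of Theorem \ref{th:main}}\label{s:proof}

The equation $\cN=0$ is equivalent to $U=\cB^{-1}G$. By \eqref{eq:U}, it is therefore equivalent to $F=\cT(F,a)$, where
\[
\cT(F,a):=\mu^{-1}\big(\cB^{-1}G-\lambda h_0\big),\qquad (F,a)\in\cS .
\]

\begin{proposition}\label{prop:T}
There is a constant $C_0$ such that, for each small $\delta$ and for $s$ close to $1$ depending on $\delta$, the map $\cT$ is continuous from $\cS$ to the compact convex subset
\[
\cC:=\{F\in B_\delta:\ \|F\|_{1/3}\le C_0\}
\]
of $C^{1/4}(M)$.
\end{proposition}

\begin{proof}
By symmetry, $\cT(F,a)$ depends only on $|\tau|$. From \eqref{eq:eta} and Proposition \ref{prop:surf}(i), the Lipschitz norm of $\omega/\eta$ is at most $C/\mu$. So Proposition \ref{prop:exp} gives $\cB^{-1}G=2\mu^2\omega/\eta+o(\mu)$ in $C^{1/3}$. Consequently, in $C^{1/3}$,
\[
\cT(F,a)=Q-(1-\omega)\frac{\lambda h_0}\mu+o(1),\qquad Q:=\frac{2\mu\omega}{\eta\,Z(t)^2}\Big(\frac{|z|}\mu-Z(t)\Big)^2 .
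\]
The middle term is supported in $\{|\tau|\le2\}$ and has Lipschitz norm $O(a)=o(1)$. By \eqref{eq:eta}, the Lipschitz norm of $Q$ is at most $C$. This gives the bound $C_0$.

We now estimate $Q$ pointwise. On $\{|\tau|\ge L-R\}$ we have $|Q|\le C\delta^2+o(1)$, by Proposition \ref{prop:shoot}(iii). On $\{1\le|\tau|\le L-R\}$ we have
\[
|Q|\le\frac{C\mu}\eta\le C\,\frac{Le^{|\tau|-L}}{|\tau|}\le Ce^{-R}+o(1).
\]
Choosing $e^{-R}=\delta^2$ and interpolating, we obtain
\[
\|\cT(F,a)\|_{1/4}\le C\delta^{3/2}+o(1)\le\delta .
\]

It remains to prove continuity. Fix $s$ and let $(F_j,a_j)\to(F,a)$ in $\cS$. Continuous dependence for \eqref{eq:ode} and Proposition \ref{prop:surf}(i) give $X_j\to X$ in $C^2(M)$. Hence $U_j\to U$ uniformly. Since $X$ is an embedding, dominated convergence gives $\cN_j\to\cN$ pointwise. Thus $G_j\to G$ pointwise and boundedly, and $\cT(F_j,a_j)\to\cT(F,a)$ in the sense of distributions. Since $\cC$ is compact, the convergence holds in $C^{1/4}$.
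\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} completed]
Let $\cS':=\cS\cap(\cC\times I)$. This set is closed. It is nonempty by Proposition \ref{prop:shoot}, because $I$ is connected. Dugundji's theorem \cite{Dug} states that a continuous map from a closed subset of a metric space to a convex subset of a normed space has a continuous extension to the whole space, with values in the same convex set. So $\cT|_{\cS'}$ extends to a continuous map $\widetilde\cT:\cC\times I\to\cC$.

Define $\Phi$ on $\cC\times I$ by $\Phi=\pm\dist(\cdot,\cS')$ on $\cU_\pm$ and $\Phi=0$ on $\cS'$. It is continuous, negative for $a=a_0/2$, and positive for $a=2a_0$. Let $\pi_I$ be the nearest point projection of $\R$ onto $I$. By Schauder's theorem, the map
\[
(F,a)\mapsto\big(\widetilde\cT(F,a),\ \pi_I(a-\Phi(F,a))\big)
\]
has a fixed point in $\cC\times I$. By the signs of $\Phi$, the number $a$ is not an endpoint of $I$. Hence $\Phi(F,a)=0$, so $(F,a)\in\cS$ and $F=\cT(F,a)$. Therefore $X(M)$ is an embedded $s$-minimal sphere with the symmetries stated in (i).

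This works for every small $\delta$ once $s$ is close enough to $1$. We may thus let $\delta=\delta(s)$ tend slowly to $0$. Property (iii) then follows from Proposition \ref{prop:shoot}. The Hausdorff convergence follows from \eqref{eq:sheet} and $|z|\le C\mu$. Since $r\le Ce^{-|\sigma|}$ for $\tau\ge0$, the area is
\[
4\pi\int_0^\infty r^2\,d\tau\longrightarrow4\pi\int_\R\sech^2\sigma\,d\sigma=8\pi .
\]
This proves (ii), and shows that $X(M)$ is not an equator.

Finally, apply the construction to the solutions $Z_1,\dots,Z_n$ of Proposition \ref{prop:Z}. We distinguish the resulting surfaces by their principal curvatures $\kappa$ and $h-\kappa$. On $[0,\tau_0]$ we have $|\kappa|\le1/r\le(1+o(1))/a$, and $\kappa(0)=\sqrt{1-a^2}/a$. For $\tau\ge\tau_0$ we have $|\kappa|\le C\mu$. Also $|h|\le C\mu/a$ everywhere. So the largest absolute value of a principal curvature of $\Sigma_s^j$ is
\[
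\frac{1+o(1)}a=\frac{1+o(1)}{Z_j(1)}\cdot\frac{\log(1/\mu)}\mu .
\]
The numbers $Z_j(1)$ are distinct, so the surfaces are pairwise non-congruent for $s$ close to $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cones}]
By Lemma \ref{lem:kernels}, Theorem \ref{th:main} applies to the second kernel in \eqref{eq:kernels}. Let $\partial E$ be one of the spheres it provides, and let $C$ be the cone over $E$. Fix $x\in\partial E$. For the half-space $\Pi=\{y:\ y\cdot\nu(x)<0\}$, the Euclidean and the spherical principal values at $x$ both vanish, by reflection. The function $(1_\Pi-1_C)(y)|x-y|^{-4-s}$ is integrable on $\R^4$. Integrating it in polar coordinates shows that the Euclidean NMC of $C$ at $x$ equals $H_E(x)=0$. By scaling, it vanishes on $\partial C\setminus\{0\}$.

The vertex is the only singular point of $\partial C$. So an isometry between two such cones fixes the origin and restricts to a congruence of the spheres.
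\end{proof}

\section{Expansion of the NMC operator}\label{s:exp}

In this section we prove Proposition \ref{prop:exp}. We write $O_\beta(A)$ for a function on $M$ whose norm $\|\cdot\|_\beta$ is at most $CA$. Fix a small $\rho\in(0,1/2)$, independent of $s$ and less than half the injectivity radius of $M$. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,\rho/2]$ and to $0$ on $[\rho,\infty)$.

On each ball of radius $\rho$ we identify $T_pM$ with $\R^2$ by an orthonormal frame with uniformly bounded derivatives. We write $q=\exp_pw$ and $dq=j(p,w)\,dw$, where $j$ is smooth and $j(p,0)=1$. The symbol $\partial_p$ denotes differentiation in $p$ with $w$ fixed.

We will use two elementary facts.
\begin{itemize}
\item[(A)] If $|f(p,w)|\le C|w|^{5/2}$ and $|\partial_pf(p,w)|\le C|w|^2$, then
\[
\int_{\R^2} f(p,w)|w|^{-3-s}\chi(|w|)\,dw=O_{1/2}(1).
\]
\item[(B)] If $k(p,q)$ is supported in $\{d(p,q)\le\rho\}$, with $|k|\le Cd(p,q)^{-1}$ and $|\nabla_pk|\le Cd(p,q)^{-2}$, then
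\[
\int_Mk(p,q)f(q)\,dq=O_{1/2}(\|f\|_\infty).
\]
\end{itemize}
In both cases the increment between two points at distance $b\le\rho$ is at most a constant times $b\log(2/b)$. For (A) this follows by integrating $\min\{|w|^{1/2},b\}|w|^{-2}$. For (B) it follows by splitting the integral at $d(p,q)=2b$.

\subsection{The operator $\cB$}

\begin{lemma}\label{lem:B}
Estimate \eqref{eq:Binv} holds for $\e\le1/12$. Moreover, there are numbers $b_\e$ with $\e b_\e\to2\pi$ such that, for every continuous $f$,
\begin{equation}\label{eq:B}
\int_M\frac{\chi(d(p,q))}{d(p,q)^{2-\e}}\,f(q)\,dq=b_\e\,\cB f(p)+O_1(\|f\|_\infty).
\end{equation}
\end{lemma}

\begin{proof}
The maximum principle and interior parabolic estimates give
\[
\|e^{u\Delta}f\|_1\le C(1+u^{-1/2})\|f\|_\infty .
\]
Define
\[
P_uf(p):=\int_M\chi(d(p,q))\,\frac{e^{-d(p,q)^2/4u}}{4\pi u}\,f(q)\,dq .
\]
On functions of $d=d(\cdot,q)$ the Laplacian is $\partial_d^2+(d^{-1}+O(d))\partial_d$. Hence $\|(\partial_u-\Delta)P_uf\|_\infty\le C\|f\|_\infty$ for $u\le1$. Duhamel's formula then yields
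\begin{equation}\label{eq:Duh}
\|e^{u\Delta}f-P_uf\|_1\le C\sqrt u\,\|f\|_\infty\qquad\text{for }u\le1 .
\end{equation}
For $u\ge1$ we have $\|P_uf\|_1\le Cu^{-1}\|f\|_\infty$. Therefore
\[
\Gamma(\e/2)\,\cB f=\int_0^\infty e^{-u}e^{u\Delta}f\;u^{\e/2-1}\,du=\int_0^\infty P_uf\;u^{\e/2-1}\,du+O_1(\|f\|_\infty).
\]
Since
\[
\int_0^\infty\frac{e^{-d^2/4u}}{4\pi u}\,u^{\e/2-1}\,du=\frac{\Gamma(1-\e/2)}{2^\e\pi}\,d^{-2+\e},
\]
we obtain \eqref{eq:B} with $b_\e=2^\e\pi\,\Gamma(\e/2)/\Gamma(1-\e/2)$.

Writing $P_uf$ as an integral in $w$, we see that $\|P_uf-f\|_\infty\le Cu^{1/4}\|f\|_{1/2}$ and $\|P_uf\|_{1/2}\le C\|f\|_{1/2}$ for $u\le1$. By \eqref{eq:Duh} the same bounds hold for $e^{u\Delta}$. Interpolation gives
\[
\|f-e^{u\Delta}f\|_{1/3}\le C\min\{u^{1/12},1\}\|f\|_{1/2}\qquad\text{for all }u>0 .
\]
Now \eqref{eq:Binv} follows from the identity
\[
\cB^{-1}f-f=\frac{\e/2}{\Gamma(1-\e/2)}\int_0^\infty e^{-u}\big(f-e^{u\Delta}f\big)\,u^{-1-\e/2}\,du,
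\]
which is verified by pairing with the eigenfunctions of $\Delta$.
\end{proof}

\subsection{The three contributions to the NMC}
Let $(F,a)\in\cS$. We insert in \eqref{eq:N} the partition
\[
1=\chi(d(p,q))+\omega(p)\chi(d(p^*,q))+\chi_3(p,q),
\]
which defines $\chi_3$, and we write $\cN=\cN_1+\cN_2+\cN_3$ accordingly. These terms come from the sheet through $X(p)$, from its mirror image, and from the rest of the surface.

For $|w|\le\rho$ and $q=\exp_pw$, put
\[
Y(p,w):=\frac{X(q)-X(p)}{\lambda(p)},\qquad R(p,w):=Y(p,w)-D_wY(p,w)\,w .
\]
Since $X$ is conformal, $D_wY(p,0)$ is a linear isometry. Proposition \ref{prop:surf}(i) gives $|D_w^2Y|+|\partial_pD_wY|\le C$. If $\rho$ is small enough, it follows that $|Y|\ge|w|/2$ and
\begin{equation}\label{eq:Y}
|Y|=|w|(1+O(|w|)),\qquad |\partial_pY|\le C|w|,\qquad |R|\le C|w|^2,\qquad |\partial_pR|\le C|w| .
\end{equation}
The vector $D_wY(p,w)\,w$ is tangent to the surface at $X(q)$. Hence $Y\cdot\nu(q)=R\cdot\nu(q)$.

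\begin{lemma}\label{lem:N1}
Let $\Lambda_s:=s(1+s)^{-2}b_\e$. Then $\cN_1=-\Lambda_s\,\cB U+O_{1/2}(1)$.
\end{lemma}

\begin{proof}
We have $\cN_1(p)=\int R\cdot\Theta\;|w|^{-3-s}\chi(|w|)\,dw$, where
\[
\Theta(p,w):=\nu(q)\Big(\frac{|w|}{|Y|}\Big)^{3+s}\psi(\lambda(p)|Y|)\,\frac{\lambda(q)^2}{\lambda(p)^2}\,j(p,w).
\]
By \eqref{eq:psi} and \eqref{eq:Y}, $|\Theta-\nu(p)|\le C|w|^{1/2}$ and $|\partial_p\Theta|\le C$. Applying (A) to $R\cdot(\Theta-\nu(p))$, we get
\begin{equation}\label{eq:N1a}
\cN_1(p)=\nu(p)\cdot\int R\,|w|^{-3-s}\chi(|w|)\,dw+O_{1/2}(1).
\end{equation}

Let $\bar Y(\varrho)$ and $\bar g(\varrho)$ be the means of $Y$ and of $\Delta_wY$ over the circle $|w|=\varrho$. Then $(\varrho\bar Y')'=\varrho\bar g$ and $\bar Y(0)=0$. So the mean of $R$ over this circle is
\[
\bar Y(\varrho)-\varrho\bar Y'(\varrho)=-\int_0^\varrho\Big(1-\log\frac\varrho v\Big)\bar g(v)\,v\,dv .
\]
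By Fubini's theorem, the integral in \eqref{eq:N1a} equals $-\int\Delta_wY(p,w)\,k_0(|w|)\,dw$, where
\[
k_0(v):=\int_v^\infty\Big(1-\log\frac\varrho v\Big)\varrho^{-2-s}\chi(\varrho)\,d\varrho=\frac s{(1+s)^2}\,v^{-1-s}\chi(v)+k_1(v).
\]
The function $k_1$ vanishes for $v\ge\rho$, and it satisfies $|k_1|\le C(1+|\log v|)$ and $|k_1'|\le C/v$.

In normal coordinates, $\lambda(p)\Delta_wY/j$ differs from $\Delta X(q)$ by a combination of $\nabla X(q)$ and $\nabla^2X(q)$. The coefficients of this combination are uniformly smooth in $(p,q)$ and vanish for $p=q$. Furthermore $\nu\cdot\Delta X=\lambda U$, so
\[
\frac{\nu(p)\cdot\Delta X(q)}{\lambda(p)}=U(q)+\Big(\frac{\lambda(q)}{\lambda(p)}\nu(p)-\nu(q)\Big)\cdot\frac{\Delta X(q)}{\lambda(q)} .
\]
The bracket is $O(d(p,q))$ and is uniformly Lipschitz in $p$. The functions $\nabla X/\lambda$ and $\nabla^2X/\lambda$ are bounded. Hence (B) applies to all of these error terms, and also to the term containing $k_1$. We are left with
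\[
\cN_1(p)=-\frac s{(1+s)^2}\int_M\frac{\chi(d(p,q))}{d(p,q)^{2-\e}}\,U(q)\,dq+O_{1/2}(1),
\]
and \eqref{eq:B} completes the proof.
\end{proof}

\begin{lemma}\label{lem:N2}
We have $\displaystyle\cN_2=\frac{2\pi}{1+s}\,\frac\omega{(2\eta)^s}+O_{1/2}(\mu^{-3/4})$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $\tau(p)\ge1$. We replace the variable of integration by its reflection and use the identities
\begin{align*}
(X(q^*)-X(p))\cdot\nu(q^*)&=(X(q)-X(p))\cdot\nu(q)+2z(p)\nu_z(q),\\
|X(q^*)-X(p)|^2&=|X(q)-X(p)|^2+4z(p)z(q).
\end{align*}
With $\eta=\eta(p)$ and $D^2:=|Y|^2+4\eta^2z(q)/z(p)$, this gives
\begin{gather*}
\cN_2(p)=\omega(p)\int f(p,w)\chi(|w|)\,dw,\\
f:=\frac{R\cdot\nu(q)+2\eta\,\nu_z(q)}{D^{3+s}}\,\psi(\lambda(p)D)\,\frac{\lambda(q)^2}{\lambda(p)^2}\,j .
\end{gather*}
By \eqref{eq:eta} and \eqref{eq:Y}, we have $D\asymp|w|+\eta$ and
\[
D^2=(|w|^2+4\eta^2)(1+O(|w|)),\qquad |\partial_pD|\le CD,\qquad |\nabla\eta|\le C\eta .
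\]
Together with \eqref{eq:psi}, these estimates imply
\[
\Big|f-\frac{2\eta\,\nu_z(p)}{(|w|^2+4\eta^2)^{(3+s)/2}}\Big|\le\frac C{(|w|+\eta)^{5/2}},\qquad |\partial_pf|\le\frac C{(|w|+\eta)^3}.
\]
Next,
\[
\int_{\R^2}\frac{2\eta\,dw}{(|w|^2+4\eta^2)^{(3+s)/2}}=\frac{2\pi}{1+s}\,(2\eta)^{-s},
\]
and the part of this integral over $|w|\ge\rho/2$ is bounded. Since $\nu_z>0$, \eqref{eq:nuz} and \eqref{eq:eta} give $0\le1-\nu_z(p)\le C\eta^2$.

Recall that $\eta\ge c\mu$. It follows that the difference between $\cN_2$ and its claimed main term has supremum at most $C\mu^{-1/2}$ and Lipschitz norm at most $C\mu^{-1}$. Interpolation gives the lemma.
\end{proof}

\begin{lemma}\label{lem:N3}
We have $\cN_3=O_1(1)$.
\end{lemma}

\begin{proof}
The function $\chi_3$ is bounded and uniformly Lipschitz. On its support, Proposition \ref{prop:surf}(ii) applies with $\rho/2$ in place of $\rho$. By \eqref{eq:psi}, the integrand of $\cN_3$, including the factor $\lambda(p)^s$, and its gradient in $p$ are bounded by
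\[
C\,\frac{\ell(p)^s\,\ell(q)^2}{(\ell(p)+\ell(q))^{2+s}} .
\]
The function $\ell$ is exponential along each half of the cylinder, and the caps have bounded area. So the integral of this expression in $q$ is bounded independently of $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exp} completed]
Estimate \eqref{eq:Binv} is part of Lemma \ref{lem:B}. By Lemmas \ref{lem:N1}, \ref{lem:N2} and \ref{lem:N3},
\[
G=\Lambda_s^{-1}\Big(\frac{2\pi}{1+s}\,\frac\omega{(2\eta)^s}+O_{1/2}(\mu^{-3/4})\Big).
\]
Since $\e\Lambda_s\to\pi/2$ and $\e=2\mu^2$, we have $\Lambda_s^{-1}=(4/\pi+o(1))\mu^2$. On the support of $\omega$ we have $|\log\eta|\le C\log(1/\mu)$ and $|\nabla\log\eta|\le C$. Hence $(2\eta)^\e=1+o(1)$ there in the Lipschitz norm. As $\|\omega/\eta\|_1\le C/\mu$, we conclude that $G=2\mu^2\omega/\eta+o(\mu)$ in $C^{1/2}(M)$, which is \eqref{eq:G}.
\end{proof}

\end{document}
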